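\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SBV}{\operatorname{SBV}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\res}{\mathbin{\llcorner}}
\allowdisplaybreaks[2]

\begin{document}

\title[Spiraling singularities for Mumford-Shah functionals]{Spiraling singularities of minimizers of vector-valued Mumford-Shah functionals in 3d}
\author{Claude}
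\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in three dimensions, minimizers of isotropic vector-valued Mumford-Shah functionals may have interior singular points at which no blowup is a cone. The functionals charge $N^{1/q}$ per unit area where $N$ components of the map jump. Our result covers every $1<q<\infty$ if there are sufficiently many components; for large $q$, two components suffice. At the singular point the jump set is close to a triple junction, which keeps rotating as one zooms in, at a rate that we determine. Hence no monotonicity formula forcing homogeneity of blowups exists for these functionals. The classical endpoint cases $q=1$ and $q=\infty$ remain open.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we exhibit a new kind of singularity for minimizers of the vector-valued Mumford-Shah functionals
\begin{align}
\label{MS}
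E_q[u]:=\int_{\Omega}|\nabla u|^2\,dx+\int_{J_u}N_u^{1/q}\,d\HH .
\end{align}
Here $\Omega\subset\R^3$, $u\in\SBV(\Omega;\R^m)$, and $N_u(x)$ is the number of components of $u$ that jump at $x$. The exponent $q$ measures how strongly the components are encouraged to share their edges. For $q=1$ one obtains $m$ independent copies of the functional of Mumford and Shah \cite{MumfordShah}. For $q=\infty$ one obtains its usual vectorial version $\int|\nabla u|^2\,dx+\HH(J_u)$. For every $q$, minimality is preserved by rigid motions and by the scaling $u\mapsto r^{-1/2}u(r\,\cdot)$.

In the plane, the analysis of singularities of the scalar functional rests on monotonicity formulas. Such formulas have been found by Bonnet \cite{Bonnet}, David and L\'eger \cite{DavidLeger}, and Fischer \cite{Fischer}. The planar theory has recently culminated in the proof of the Mumford-Shah conjecture by Deangelis \cite{Deangelis}; see also \cite{OpenAI}. In particular, every blowup of a planar jump set is a cone: a line, a half-line, or a triple junction.

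Much less is known in three dimensions. The jump set is smooth outside of a set of dimension less than two \cite{AFPRegularity,DePhilippisFigalli}. Where the Dirichlet energy is small, Lemenant \cite{Lemenant} has shown that it has the structure that Taylor \cite{Taylor} found for soap films. The monotonicity formula of Bucur and Luckhaus \cite{BucurLuckhaus} holds in any dimension, but only below a small energy threshold, and that of Lemenant \cite{LemenantRigidity} requires a geometric constraint on the jump set. What is missing is a formula showing that blowups are homogeneous, which would reduce the study of singularities to the classification of cones. Even a conjectural list of singularities is lacking: David \cite{DavidBook} suggested a further conical minimizer in $\R^3$, but the computations of Merlet \cite{Merlet} speak against this candidate.

Our first main result states that for every $q$ strictly between the two classical values, this approach fails. If
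\begin{align}
\label{Smallness}
\eps:=m^{1/q}-(m-1)^{1/q}
\end{align}
is smaller than a universal constant, there are piecewise affine boundary data for which every bounded minimizer of \eqref{MS} has an interior point at which \emph{no blowup of the jump set is a cone}. Note that $\eps$ is small for any given $q\in(1,\infty)$ once $m$ is large, and for all $m\geq2$ once $q$ is large.

Our second main result describes the singularity. At each small scale $r$ the jump set is close to a triple junction, and this junction rotates by an angle approximately proportional to $\log\frac1r$. The axis of rotation is orthogonal to the triple line, so the triple line spirals into the singular point.

The mechanism is as follows. The first $m-1$ components jump across a stiff triple junction. The last component may jump across its sheets at the small additional price $\eps$. On one of the sheets it does so only up to a crack front, which ends on the triple line. Near the end of this front, the Dirichlet energy exerts a nonzero torque on every spherical shell. A cone cannot transmit torque about its vertex, so the surface has to twist.

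Spiraling interfaces are known for non-variational competition systems \cite{TerraciniVerziniZilio}. They have also been constructed to show nonuniqueness of homogeneous blowups in two-phase problems \cite{AllenKriventsov,BadgerEngelsteinToro}. We are not aware of an earlier example for absolute minimizers of an isotropic and scale-invariant Mumford-Shah functional in three dimensions. We stress that we do not settle the question for the scalar functional or for $q=\infty$; see Remark~\ref{RemarkScalar}.

{\bf Notation.}
For $\SBV$ functions and Caccioppoli partitions we follow \cite{AFP}. Inclusions between jump sets are understood up to $\HH$-null sets. For a measurable set $A$, we write $\overline A$ for the support of $1_A\,dx$ and $\partial^*A$ for the reduced boundary. Balls without a specified center are centered at the origin.

With $\varphi$ denoting the angle around the $x_3$-axis, we define the wedges
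\begin{align*}
Y_1:=\{0<\varphi<\tfrac{2\pi}3\},\qquad Y_2:=\{-\tfrac{2\pi}3<\varphi<0\},\qquad Y_3:=\{\tfrac{2\pi}3<\varphi<\tfrac{4\pi}3\},
\end{align*}
and the triple junction $Y:=\bigcup_i\partial Y_i$. The $x_3$-axis is called the spine of $Y$. The open faces of $Y_1$ are $\Gamma:=\{\varphi=0\}$ and $\Gamma':=\{\varphi=\frac{2\pi}3\}$. We denote by $b_i$ the horizontal unit vector bisecting $Y_i$, so that $n_{ij}:=(b_j-b_i)/\sqrt3$ is the unit normal pointing from $Y_i$ into $Y_j$. Finally, $x^*:=(x_1,-x_2,x_3)$.

\section{Main Results}

Let $1<q<\infty$ and $m\geq 2$. Define $\eps\in(0,1)$ by \eqref{Smallness} and set
\begin{align*}
a:=(m-1)^{1/q}\geq1,\qquad \gamma:=\eps/a,\qquad L:=9a/\sqrt\eps .
\end{align*}
Given $\Lambda\geq1$, let $\bar v_1(x):=\Lambda x_3$, $\bar v_2(x):=-\Lambda x_3$, and $\bar v_3(x):=2\Lambda$. Our boundary data are
\begin{align}
\label{Data}
\bar u:=(L\bar\chi,\ldots,L\bar\chi,\sqrt\eps\,\bar v),\qquad\text{where }\bar\chi:=i\text{ and }\bar v:=\bar v_i\text{ on }Y_i .
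\end{align}
By a \emph{minimizer} we mean a bounded function minimizing $E_q$ among all $u\in\SBV(B_2;\R^m)$ with $u=\bar u$ outside of $B_1$. Minimizers exist by Lemma~\ref{LemmaReduction} below. We denote by $K:=\spt(\HH\res J_u)$ the closed jump set.

\begin{theorem}[A singularity without conical blowups]
\label{TheoremNoCone}
There are universal constants $\Lambda\geq1$ and $\eps_0>0$ with the following property. Let $1<q<\infty$ and $m\geq2$ satisfy $m^{1/q}-(m-1)^{1/q}\leq\eps_0$. Then for every minimizer with the data \eqref{Data} there is a point $x_0\in K\cap B_{1/2}$ such that no local Hausdorff limit of a sequence $r_k^{-1}(K-x_0)$, $r_k\to0$, is a cone with vertex $0$.
\end{theorem}

In particular, there is no analogue for $E_q$ of the monotonicity formulas for minimal surfaces or of Weiss \cite{Weiss}. That is, there is no bounded scale-invariant quantity that is monotone in the radius, passes to blowup limits, and is constant only on cones.

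\begin{theorem}[Rate of rotation]
\label{TheoremSpiral}
There is a universal constant $c_*>0$ with the following property. Let $\eta>0$, let $\eps$ be small enough depending only on $\eta$, and let $u$ be a minimizer. Then the point $x_0$ in Theorem~\ref{TheoremNoCone} may be chosen such that there are a number $t_0$, a sign $\sigma\in\{\pm1\}$, and a Lipschitz curve $Q:[t_0,\infty)\to SO(3)$ satisfying:
\begin{itemize}
\item[i)] For all $t\geq t_0$, inside of $B_1$ each of the sets $e^t(K-x_0)$ and $Q(t)Y$ lies within distance $\eta$ of the other.
\item[ii)] The angular velocity $\omega(t)$, defined by $\dot Q b=Q(\omega\times b)$ for all $b\in\R^3$, obeys
\begin{align*}
\limsup_{T\to\infty}\frac1T\int_{t_0}^T|\omega(t)-\sigma c_*\gamma\,e_2|\,dt\leq\eta\gamma .
\end{align*}
\end{itemize}
\end{theorem}

By ii), there are arbitrarily late intervals of length $2\pi/(c_*\gamma)$ on which $\int|\omega-\sigma c_*\gamma e_2|\,dt\leq C\eta$. On each of them, the direction $Q(t)e_3$ of the triple line runs through a full great circle, up to an error $C\eta$. The constant is $c_*=2\beta/(\sqrt3\pi)$, with $\beta$ given by \eqref{Beta} below.

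\begin{remark}
\label{RemarkScalar}
The balance of torques in Proposition~\ref{PropositionTorque} holds, with the same proof, for the scalar Mumford-Shah functional. It shows that a scalar minimizer in $\R^3$ whose jump set is a cone and whose gradient is homogeneous of degree $-\frac12$ must satisfy
\begin{align*}
\int_{\mathbb S^2}(x\cdot\nabla u)\;x\times\nabla u\,d\HH=0 .
\end{align*}
For $E_q$ with small $\eps$ we can identify the only candidate for a cone and show that it violates this condition. In the scalar case we have no such classification, and the existence of spirals in $\R^3$ remains open.
\end{remark}

\section{A balance of torques}

We first reduce the problem to one for a partition and a scalar function. A \emph{pair} $(\chi,v)$ consists of a $\BV$ function $\chi$ with values in $\{1,2,3\}$ and a bounded scalar $\SBV$ function $v$. We call $A_i:=\{\chi=i\}$ the phases, denote by $\nu_i$ the outer normal of $A_i$, and set $\Sigma_{ij}:=\partial^*A_i\cap\partial^*A_j$. The energy of a pair is
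\begin{align}
\nonumber
F[\chi,v]&:=E_q[(L\chi,\ldots,L\chi,\sqrt\eps v)]
\\
\label{F}
&=a\HH(J_\chi)+\HH(J_v\setminus J_\chi)+\eps\bigg(\int|\nabla v|^2\,dx+\HH(J_v\cap J_\chi)\bigg).
\end{align}
A pair is \emph{minimal} in a ball if it minimizes $F$ under compactly supported modifications. Minimality is preserved by the rescaling $(\chi(x+r\,\cdot),r^{-1/2}v(x+r\,\cdot))$. Comparison with a constant pair gives
\begin{align}
\label{AreaBound}
\HH(J_\chi\cap B_r(x))\leq8\pi r^2
\end{align}
for any ball in which the pair is minimal.

\begin{lemma}
\label{LemmaReduction}
Minimizers exist. For each minimizer $u$ there is a pair $(\chi,v)$ with $J_u=J_\chi\cup J_v$ that minimizes $F$ in $B_2$ among all pairs equal to $(\bar\chi,\bar v)$ outside of $B_1$.
\end{lemma}
\begin{proof}
We have $N^{1/q}=c_q\int_0^\infty(1-e^{-sN})s^{-1-1/q}\,ds$. If each component is selected independently with probability $1-e^{-s}$, then $1-e^{-sN}$ is the probability that one of $N$ given components is selected. Hence the surface term in \eqref{MS} is a positive linear combination of the terms $\HH(J_{(u_i)_{i\in I}})$, $\emptyset\neq I\subset\{1,\ldots,m\}$. Existence follows by truncation and Ambrosio's theorems \cite[Theorems~4.7 and 4.8]{AFP}.

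Let $u$ be a minimizer and set $u^{j}:=(u_j,\ldots,u_j,u_m)$ for $j<m$. By strict concavity of $N\mapsto N^{1/q}$, the average of the energies $E_q[u^j]$ is at most $E_q[u]$, and strictly smaller unless $u_1,\ldots,u_{m-1}$ have the same jump set. Thus $u^1$ is a minimizer with the same jump set as $u$. It remains to show that $s:=u_1/L$ takes only the values $1,2,3$.

Set $d:=\min\{\dist(s,\{1,2,3\}),\frac12\}$. For $t\in(0,\frac12)$ and $j\in\{1,2,3\}$, replace $s$ by the nearest integer on $\{d<t\}$ and by $j$ elsewhere. By the coarea formula, the area $P(t)$ of the newly created jumps satisfies $\int_0^{1/2}2tP(t)\,dt\leq2\int d|\nabla s|\,dx$. A jump of $s$ with $\max\{d^+,d^-\}>t$ disappears for at least one $j$. Creating a jump of $s$ costs at most $a$ per unit area, and removing one saves at least $\eps$. We average the minimality inequality over $j$ and integrate it against $2t\,dt$, which yields
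\begin{align}
\label{Rounding}
\frac{L^2}4\int|\nabla s|^2\,dx+\frac\eps3\int_{J_s}\max\{d^+,d^-\}^2\,d\HH\leq2a\int d|\nabla s|\,dx .
\end{align}
As $d=0$ outside of $B_1$, we deduce $\int d^2\,dx\leq|D(d^2)|(B_2)\leq\frac{8a}\eps\int d|\nabla s|\,dx$. Therefore $\|d\|_{L^2}\leq\frac{8a}\eps\|\nabla s\|_{L^2}$. Inserting this into \eqref{Rounding} gives $L^2\|\nabla s\|_{L^2}^2\leq64a^2\eps^{-1}\|\nabla s\|_{L^2}^2$. By our choice of $L$ we get $\nabla s=0$, and then $d=0$.
\end{proof}

The next identity is the reason for the spiraling. Its left-hand side is the torque transmitted through a spherical shell by surface tension, which vanishes for a cone. Its right-hand side comes from the Dirichlet energy. We fix a nonnegative $\psi\in C_c^\infty((1,2))$ with $\int\psi(s)s^3\,ds=1$, and we write $\psi$ also for $\psi(|y|)$.

\begin{proposition}
\label{PropositionTorque}
Let $(\chi,v)$ be minimal in $B_3$ with $J_v\subset J_\chi$. Let $\nu$ be a unit normal of $J_\chi$ and set $\vartheta:=1+\gamma1_{J_v}$. Then
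\begin{align}
\label{Torque}
\int_{J_\chi}\vartheta\,\psi\,(y\cdot\nu)\;y\times\nu\,d\HH=\gamma\,\TT[v],
\qquad
\TT[v]:=-2\int\psi\,(y\cdot\nabla v)\;y\times\nabla v\,dy .
\end{align}
\end{proposition}
\begin{proof}
Deforming both $\chi$ and $v$ by the flow of a smooth compactly supported vector field $X$ gives the equilibrium equation
\begin{align}
\label{Equilibrium}
\int_{J_\chi}\vartheta(\dv X-\nu\cdot DX\nu)\,d\HH+\gamma\int|\nabla v|^2\dv X-2\nabla v\cdot DX\nabla v\,dy=0 .
\end{align}
For $n\in\R^3$ choose $X=\zeta(|y|)\,n\times y$, where $\zeta'(s)=s\psi(s)$ and $\zeta(2)=0$. Then $\dv X=0$, and $p\cdot DXp=\psi\,(y\cdot p)\;n\cdot(y\times p)$ for every $p\in\R^3$.
\end{proof}

We shall also use the paired calibration of $Y$ by Lawlor and Morgan \cite{LawlorMorgan}. By the divergence theorem, any partition $\chi$ and any $\zeta\in C^1_c$ satisfy
\begin{align}
\label{Calibration}
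\frac12\sum_{i<j}\int_{\Sigma_{ij}}\zeta\,|\nu_i-n_{ij}|^2\,d\HH=\int_{J_\chi}\zeta\,d\HH+\frac1{\sqrt3}\sum_i\int_{A_i}b_i\cdot\nabla\zeta\,dx .
\end{align}
Both sides vanish for $\chi=\bar\chi$.

\section{Proof of the main results}

We now prove both theorems, assuming the following proposition. Its proof occupies Section~\ref{SectionPoint}.

\begin{proposition}
\label{PropositionPoint}
There are universal constants $\Lambda$, $C$, $r_0>0$ and a universal function $W\in C^{1/2}(\overline{Y_1})\cap H^1_{loc}(\overline{Y_1})$, homogeneous of degree $\frac12$ and with
\begin{align}
\label{Beta}
\beta:=\int_{\Gamma'\cap\mathbb S^2}W^2x_3\,d\mathcal H^1>0,
\end{align}
such that the pairs from Lemma~\ref{LemmaReduction} have the following properties if $\eps$ is small enough.
\begin{itemize}
\item[i)] In $B_{1/2}$ we have $\partial^*A_3\subset J_v\subset J_\chi$. For $x\in\overline{A_i}\cap B_{1/2}$ and $r\leq r_0$,
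\begin{align*}
|A_i\cap B_r(x)|\geq\tfrac14|B_r|,\qquad\int_{B_r(x)}|\nabla v|^2\,dy\leq Cr^2 .
\end{align*}
On $\overline{A_i}\cap B_{1/2}$ the function $v|_{A_i}$ has a representative $v_i$ with $|v_i(x)-v_i(x')|\leq C|x-x'|^{1/2}$ for $|x-x'|\leq r_0$.
\item[ii)] There is a point $x_0\in\overline{A_1}\cap\overline{A_2}\cap\overline{A_3}\cap B_{2/5}$ with $v_1(x_0)=v_2(x_0)$ for which the following holds. Set $\tilde v:=v-v_i(x_0)$ on $A_i$ and
\begin{align*}
\chi^t(y):=\chi(x_0+e^{-t}y),\qquad v^t(y):=e^{t/2}\tilde v(x_0+e^{-t}y),\qquad A_i^t:=\{\chi^t=i\}.
\end{align*}
Any sequence of such rescalings with $\eps\to0$ and $t\to\infty$ has a subsequence along which, after a fixed rotation,
\begin{align*}
\overline{A_i^t}\to\overline{Y_i},\qquad\HH\res J_{\chi^t}\rightharpoonup\HH\res Y,\qquad\nabla v^t\to\nabla V\ \text{ in }L^2_{loc},
\end{align*}
the sets converging locally in Hausdorff distance. Here $V(x)=\pm W(x_1,x_2,\sigma x_3)$ on $Y_1$ for some $\sigma\in\{\pm1\}$, $V(x)=-V(x^*)$ on $Y_2$, and $V=0$ on $Y_3$.
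\end{itemize}
\end{proposition}

Let $\tilde F$ be the energy \eqref{F} with $J_v\cap J_\chi$ replaced by $(J_v\cap J_\chi)\cup\partial^*A_3$. Then $F\leq\tilde F$, and by i) equality holds for our pair in $B_{1/2}$. So the pair also minimizes $\tilde F$ there. The advantage of $\tilde F$ is that it does not change if one constant is added to $v$ on $A_1\cup A_2$ and another one on $A_3$. In particular, $(\chi,\tilde v)$ minimizes $\tilde F$ in $B_{1/2}$.

Let us compute the torque of $V$. We have $y\cdot\nabla V=V/2$, and the vector fields $\psi\,n\times y$ are divergence-free. Thus
\begin{align*}
\TT[V]=-\frac12\sum_i\int_{\partial Y_i}\psi\,V^2\;y\times\nu_i\,d\HH .
\end{align*}
The two contributions on $\Gamma$ cancel. For $y\in\Gamma'$ we have $y\times n_{13}+y^*\times n_{23}=-\sqrt3\,y_3e_2$. By homogeneity and the normalization of $\psi$, we obtain
\begin{align}
\label{ModelTorque}
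\TT[V]=\sigma\tfrac{\sqrt3}2\beta\,e_2\neq0 .
\end{align}

\begin{proof}[Proof of Theorem~\ref{TheoremNoCone}]
By Proposition~\ref{PropositionPoint} and \eqref{ModelTorque}, we have $|\TT[v^t]|\geq\beta/2$ for all small $\eps$ and all large $t$. Fix such an $\eps$. Then \eqref{Torque} yields
\begin{align}
\label{NotRadial}
\int_{J_{\chi^t}\cap B_2}|y\cdot\nu|\,d\HH\geq c\gamma>0\qquad\text{for all large }t .
\end{align}

Suppose that $e^{t_k}(K-x_0)$ converges to a cone $K_\infty$ for some $t_k\to\infty$, and write $(\chi_k,v_k):=(\chi^{t_k},v^{t_k})$. Along a subsequence, $\chi_k\to\chi_\infty$ in $L^1_{loc}$, and H\"older extensions of $v_k$ from each phase converge locally uniformly. This defines a limit $v_\infty\in\SBV_{loc}$ with $J_{v_\infty}\subset J_{\chi_\infty}$ and $v_k\to v_\infty$ in $L^2_{loc}$.

In $B_{1/2}$ we have $K=\bigcup_{i<j}\overline{A_i}\cap\overline{A_j}$. So at each point of $K_\infty$ two phases of $\chi_\infty$ have lower density at least $\frac14$, and $|K_\infty|=0$. Outside of the cone $K_\infty$ the function $\chi_\infty$ is locally constant. It is therefore homogeneous of degree zero, and $y\cdot\nu=0$ on $J_{\chi_\infty}$. By Reshetnyak's continuity theorem \cite[Theorem~2.39]{AFP} this contradicts \eqref{NotRadial}, provided that the perimeters of the phases converge.

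To see that they do, choose $R>2$ such that the weak limit of the energy measures does not charge $\partial B_R$, nor does $\HH\res J_{\chi_\infty}$. Let $R'>R$. Choose $s\in(R,R')$ with $\HH(\partial B_s\cap\{\chi_k\neq\chi_\infty\})\to0$ along a subsequence, and a cutoff $\zeta\in C_c^1(B_{R'})$ equal to $1$ on $B_R$. Consider the pair given by $(\chi_\infty,v_\infty)$ in $B_s$ and by $(\chi_k,v_k)$ outside, except that on $\{\chi_k=\chi_\infty\}$ its second entry is $\zeta v_\infty+(1-\zeta)v_k$. Its jumps lie in $J_{\chi_k}\cup J_{\chi_\infty}\cup(\partial B_s\cap\{\chi_k\neq\chi_\infty\})$. Using it as a competitor and letting $k\to\infty$ and then $R'\to R$, we find
\begin{align*}
\limsup_{k\to\infty}\tilde F[\chi_k,v_k;B_R]\leq\tilde F[\chi_\infty,v_\infty;B_R].
\end{align*}
On these pairs, $\tilde F$ is a positive combination of $\HH(J_\chi)$, $\int|\nabla v|^2\,dy$, and $\HH(J_{(v,1_{A_3})})$. Each of these is lower semicontinuous, so each converges. As $2\HH(J_\chi)$ is the sum of the three perimeters, these converge as well.
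\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremSpiral}]
We write $o(1)$ for quantities that tend to zero along every sequence with $\eps\to0$ and $t\to\infty$. We set
\begin{align*}
\alpha(t)^2:=\int_{J_{\chi^t}\cap B_2\setminus B_1}(y\cdot\nu)^2\,d\HH .
\end{align*}

\emph{Step 1: A Weiss identity with a remainder.} Translate $x_0$ to the origin and write $r=|x|$, $\nu_r=\nu\cdot x/r$. Fix a small $\rho>0$. Let $0\leq\xi(r)\leq1$ be equal to $1$ on $[e^{-T},\rho]$ and supported in $[\frac12e^{-T},2\rho]$, with $|\xi'|\leq C/r$. In what follows, all terms containing $\xi'$ are bounded independently of $T$, by \eqref{AreaBound} and Proposition~\ref{PropositionPoint}~i).

Equation \eqref{Equilibrium} with $X=\xi r^{-2}x$ gives
\begin{align*}
2\int_{J_\chi}\vartheta\xi\frac{\nu_r^2}{r^2}\,d\HH+\gamma\int\frac\xi{r^2}\big(4|\partial_r\tilde v|^2-|\nabla\tilde v|^2\big)\,dx=O(1).
\end{align*}
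The variation $(1+s\xi r^{-2})\tilde v$ does not increase the surface terms of $\tilde F$. Hence $\int\xi r^{-2}|\nabla\tilde v|^2\,dx=2\int\xi r^{-3}\tilde v\,\partial_r\tilde v\,dx+O(1)$. We combine these two formulas with the identity $\dv(\tilde v^2r^{-4}x)=2r^{-3}\tilde v\,\partial_r\tilde v-r^{-4}\tilde v^2$, which we integrate against $\xi$ over each phase. This yields
\begin{align*}
&2\int_{J_\chi}\vartheta\xi\frac{\nu_r^2}{r^2}\,d\HH+4\gamma\int\frac\xi{r^2}\Big(\partial_r\tilde v-\frac{\tilde v}{2r}\Big)^2dx
\\&\qquad
=-\gamma\sum_i\int_{\partial^*A_i}\xi\,\frac{(v_i-v_i(x_0))^2}{r^4}\,x\cdot\nu_i\,d\HH+O(1).
\end{align*}
The sum on the right-hand side is what prevents monotonicity. By the H\"older estimate, it is bounded by $C\int_{J_\chi}\xi|\nu_r|r^{-2}\,d\HH$. Moreover, $\int_{J_\chi}\xi r^{-2}\,d\HH\leq CT$ by \eqref{AreaBound}. Young's inequality gives $\int_{J_\chi}\xi\nu_r^2r^{-2}\,d\HH\leq C\gamma^2T+O(1)$, and therefore
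\begin{align}
\label{Cesaro}
\limsup_{T\to\infty}\frac1T\int_{t_0}^T\alpha(t)\,dt\leq C\gamma .
\end{align}

\emph{Step 2: The moving frame.} The moments $M_i(t):=\int_{A_i^t}\psi\,y\,dy$ are Lipschitz in $t$, with
\begin{align}
\label{MomentDerivative}
\dot M_i=\int_{\partial^*A_i^t}\psi\,(y\cdot\nu_i)\,y\,d\HH .
\end{align}
The corresponding moment of $Y_i$ is $\frac{\sqrt3\pi}2b_i$. Define $Q(t)$ as the maximizer of $Q\mapsto\sum_iM_i(t)\cdot Qb_i$ on $SO(3)$. For the moments of the wedges $Q_0Y_i$, the maximum is nondegenerate and attained only at $Q_0$. So for small $\eps$ and large $t$, the rotation $Q(t)$ is a smooth function of the moments, and it converges to the rotation in Proposition~\ref{PropositionPoint}~ii). This proves assertion i), as well as
\begin{align}
\label{Frame}
M_i=\tfrac{\sqrt3\pi}2Qb_i+o(1),\qquad\sum_iM_i\times Qb_i=0 .
\end{align}
By \eqref{ModelTorque}, we have $\TT[v^t]=\sigma\frac{\sqrt3}2\beta\,Qe_2+o(1)$. The sign $\sigma$ does not depend on $t$, because $\TT[v^t]$ and $Q(t)$ are continuous in $t$.

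By \eqref{Calibration} and the convergence of the area, $\int_{B_2}|\nu_i-Qn_{ij}|^2\,d\HH=o(1)$ on the interface between $A_i^t$ and $A_j^t$. We may therefore replace $\vartheta\,y\times\nu_i$ by $y\times Qn_{ij}$ in \eqref{Torque}, at the cost of an error $o(1)\alpha(t)$. In view of \eqref{MomentDerivative}, the result is
\begin{align*}
-\frac1{\sqrt3}\sum_i\dot M_i\times Qb_i=\sigma\tfrac{\sqrt3}2\beta\gamma\,Qe_2+o(1)(\gamma+\alpha(t)).
\end{align*}
On the other hand, $\sum_ib_i\times(\omega\times b_i)=\operatorname{diag}(\frac32,\frac32,3)\,\omega$. Differentiating the second relation in \eqref{Frame}, we get
\begin{align*}
-\sum_i\dot M_i\times Qb_i=\sum_iM_i\times Q(\omega\times b_i)=\tfrac{\sqrt3\pi}2\,Q\big(\operatorname{diag}(\tfrac32,\tfrac32,3)+o(1)\big)\omega .
\end{align*}
The last two formulas show that $\omega=\sigma\frac{2\beta}{\sqrt3\pi}\gamma e_2+o(1)(\gamma+\alpha(t))$ for a.\,e.\ $t$. Assertion ii) now follows from \eqref{Cesaro}.
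\end{proof}

\section{Construction of the singular point}
\label{SectionPoint}

It remains to prove Proposition~\ref{PropositionPoint}. We first show that $v$ is H\"older continuous on each phase, uniformly in $\eps$. We then identify the limit problem for $\eps\to0$, classify its entire minimizers, and locate $x_0$. No constant depends on $a$; in arguments by contradiction, $a$ may vary along the sequence.

We measure the deviation of a pair from a pure partition by
\begin{align*}
\mu:=\eps|\nabla v|^2\,dx+\HH\res(J_v\setminus J_\chi).
\end{align*}
We will use a weak Poincar\'e inequality. If $G$ is bounded, open, and convex and $c$ is a median of $v$ in $G$, the relative isoperimetric inequality and the coarea formula give for all $\tau>0$
\begin{align}
\label{Poincare}
|G\cap\{|v-c|>\tau\}|\leq C_G\bigg(\HH(J_v\cap G)+\frac1\tau\int_G|\nabla v|\,dx\bigg).
\end{align}
We also recall the related compactness theorem of De~Giorgi, Carriero, and Leaci \cite{DGCL}, \cite[Proposition~7.5]{AFP}. If $\HH(J_{v_k}\cap G)\to0$ and $\nabla v_k$ is bounded in $L^2(G)$, then after subtracting constants a subsequence converges in measure to a function in $H^1(G)$, and the gradients converge weakly.

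\subsection{Limits of the partition}

By a \emph{model partition} we mean a function $\chi:\R^3\to\{1,2,3\}$ whose nonempty phases are the whole space, two half-spaces, or the images of $Y_1,Y_2,Y_3$ under a rigid motion. These phases are convex. Each of them fills at least one third of any ball centered in its closure.

The least positive degree of a homogeneous harmonic function with zero Neumann data on such a phase is $1$; for the wedge, the degrees are $\frac32j+l$ with $j,l\in\mathbb N_0$. Separation of variables thus gives a Liouville theorem: a harmonic function with zero Neumann data and with Dirichlet energy $O(R^2)$ on $B_R$ is constant.

\begin{lemma}
\label{LemmaPartition}
Let $(\chi_k,v_k)$ be minimal in $B_{R_k}$, where $R_k\to\infty$, $\eps_k\to0$, and $\mu_k(B_R)\to0$ for every $R$. Then a subsequence of $\chi_k$ converges in $L^1_{loc}$ to a model partition $\chi_\infty$, and $\HH\res J_{\chi_k}\rightharpoonup\HH\res J_{\chi_\infty}$.
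\end{lemma}
\begin{proof}
Decreasing $R_k$, we may assume that $\mu_k(B_{R_k})\leq R_k^{-12}$. Round $z_k:=\sqrt{\eps_k}v_k$ to a grid of mesh $R_k^{-2}$. For a suitable offset of the grid, the coarea formula shows that the rounded function $p_k$ satisfies
\begin{align*}
\HH(B_{R_k}\cap J_{p_k}\setminus J_{z_k})\leq R_k^2\int_{B_{R_k}}|\nabla z_k|\,dx\to0,\qquad\int_{B_{R_k}}|p_k-z_k|^2\,dx\to0 .
\end{align*}
Using a cutoff, we may thus replace $z_k$ by $p_k$ in $B_{R_k-1}$ and increase $F$ by $o(1)$ only.

Let $\mathcal P_k$ be the finite partition into the level sets of $(\chi_k,p_k)$, and let $S_k$ be its set of interfaces. Then $J_{\chi_k}\subset S_k$ and $\HH(S_k\setminus J_{\chi_k})\to0$. Any compactly supported modification of $\mathcal P_k$ with finitely many cells is realized by a piecewise constant pair, whose energy is at most $a_k+\eps_k$ times the area of the interfaces. Dividing by $a_k$, we see that in each fixed ball $\mathcal P_k$ minimizes the area of the interfaces up to $o(1)$. We now apply the compactness theorem for Caccioppoli partitions \cite[Theorem~4.19]{AFP} and the usual cutting and pasting along generic spheres; compare \cite[Theorem~13]{DeLellisFocardi}. It follows that a subsequence converges to a locally minimal Caccioppoli partition $\mathcal P$ of $\R^3$, whose set of interfaces $S_\infty$ satisfies $\HH\res S_k\rightharpoonup\HH\res S_\infty$.

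By \cite{MassariTamanini}, $S_\infty$ is closed up to a null set. It is a minimal set in the sense of Mumford and Shah. This means that it minimizes area among closed sets that agree with it outside of a ball and separate all exterior points that it separates; indeed, any such set induces a competitor for $\mathcal P$. By a theorem of David \cite[Theorem~1.9]{DavidMinimal}, which builds on \cite{Taylor}, a nonempty minimal set in this sense is a plane, a triple junction, or a cone over the edges of a regular tetrahedron.

In each case, any two cells $P,P'$ of $\mathcal P$ are adjacent. Take a ball $B$ centered on their interface that meets no other cell. For the approximating cells $P_k,P_k'$,
\begin{align*}
\HH(\partial^*P_k\cap\partial^*P_k'\cap B)\geq\HH(\partial^*P_k\cap B)+\HH(\partial^*P'_k\cap B)-\HH(S_k\cap B),
\end{align*}
and the right-hand side has a positive lower limit. Since $\HH(S_k\setminus J_{\chi_k})\to0$, the function $\chi_k$ takes different values on $P_k$ and $P_k'$. Hence $\mathcal P$ has at most three cells, and they are the phases of $\chi_\infty$.
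\end{proof}

\subsection{Uniform estimates}

We call a ball $B_r(x)$ \emph{$\delta$-flat} if $\eps\leq\delta$, the pair is minimal in $B_{r/\delta}(x)$, and $\mu(B_{r/\delta}(x))\leq\delta r^2$. After rescaling, Lemma~\ref{LemmaPartition} applies to any sequence of $\delta_k$-flat balls with $\delta_k\to0$.

\begin{lemma}
\label{LemmaGood}
There are universal constants $\delta_0>0$ and $C$ with the following property. Call $x$ \emph{$\rho$-good} if $B_r(x)$ is $\delta_0$-flat for all $r\leq\rho$. Let $x,x'$ be $\rho$-good Lebesgue points of $v$ at which $A_i$ has density one, with $|x-x'|\leq\rho/2$. Then
\begin{align}
\label{VolumeDensity}
&|A_i\cap B_r(x)|\geq\tfrac14|B_r|\qquad\text{for all }r\leq\rho,
\\
\label{Riesz}
&|v(x)-v(x')|\leq C\big(I(x)+I(x')\big),\qquad\text{where }I(x):=\int_{B_\rho(x)}\frac{|\nabla v(y)|}{|x-y|^2}\,dy .
\end{align}
\end{lemma}
\begin{proof}
If \eqref{VolumeDensity} failed along a sequence with $\delta_0\to0$, we could rescale at the smallest radius at which the volume fraction equals $\frac14$. A phase of the limiting model partition would then fill at least a quarter of $B_r$ for all $r\leq1$, and exactly a quarter of $B_1$. But its closure contains the origin, so it fills at least a third of $B_1$.

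We next claim that for each $\delta_0$-flat ball $B_r(x)$ there is a number $c(x,r)$ with
\begin{align*}
\big|A_i\cap B_r(x)\cap\{|v-c(x,r)|>\tau\}\big|\leq\tfrac1{100}|B_r|\qquad\text{for all }\tau>\frac C{r^2}\int_{B_r(x)}|\nabla v|\,dy .
\end{align*}
It suffices to verify this along a subsequence of any given sequence with $B_r(x)=B_1$, $\delta_0\to0$, and $C\to\infty$. We apply Lemma~\ref{LemmaPartition}. If the limiting phase $i$ does not meet $B_1$, there is nothing to prove. Otherwise, take a convex set $G$ that is compactly contained in its intersection with $B_1$ and exhausts this intersection up to a volume $\frac1{200}|B_1|$. Then $\HH(J_v\cap G)\leq\HH(J_\chi\cap G)+\mu(G)\to0$, and the claim follows from \eqref{Poincare}.

By \eqref{VolumeDensity}, the set $A_i\cap B_{r/2}(x)$ has volume at least $\frac1{32}|B_r|>\frac2{100}|B_r|$. Hence
\begin{align*}
|c(x,r)-c(x,r/2)|\leq Cr^{-2}\int_{B_r(x)}|\nabla v|\,dy .
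\end{align*}
Summing over dyadic radii gives $|v(x)-c(x,\rho)|\leq CI(x)$, and likewise for $x'$. Since $B_{\rho/2}(x)\subset B_\rho(x)\cap B_\rho(x')$, the same argument bounds $|c(x,\rho)-c(x',\rho)|$ by $C(I(x)+I(x'))$.
\end{proof}

The next lemma plays the role of the energy decay estimate of Lemenant \cite{Lemenant}. That result does not apply here, as our deviation from minimality does not decay with the radius. As in \cite{Lemenant}, we use a stopping time argument and cut out the bad balls.

\begin{lemma}
\label{LemmaMorrey}
There is a universal constant $C_1$ with the following property. If $(\chi,v)$ is minimal in $B_1$ and $\eps+\mu(B_1)\leq C_1^{-2}$, then
\begin{align*}
\mu(B_r(x))\leq C_1(\eps+\mu(B_1))\,r^2\qquad\text{for all }x\in B_{3/4}\text{ and }r\leq\tfrac14 .
\end{align*}
\end{lemma}
\begin{proof}
Suppose that the statement fails for $C_1=k$ at a point $x_k$. Set $\lambda_k:=k(\eps_k+\mu_k(B_1))$, so that $\lambda_k\to0$ and $\eps_k/\lambda_k\to0$. All radii with $\mu_k(B_r(x_k))>\lambda_kr^2$ are less than $k^{-1/2}$. We rescale around $x_k$ at such a radius that is at least half of their supremum. The rescaled pairs satisfy
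\begin{align*}
\mu_k(B_1)>\lambda_k,\qquad\mu_k(B_R)\leq\lambda_kR^2\quad\text{for each }R>2\text{ and large }k .
\end{align*}
Along a subsequence, $\mu_k/\lambda_k\rightharpoonup\mu_\infty\neq0$, and $\chi_k$ converges to a model partition.

Let $z_k:=\sqrt{\eps_k/\lambda_k}\,v_k$. On each nonempty limiting phase $i$, there are constants $c_{k,i}$ such that $z_k-c_{k,i}$ converges locally in measure, with weak convergence of the gradients. For the other phases we set $c_{k,i}:=0$. Adding $\phi1_{A_i}$ to $z_k$, with $\phi\in C_c^1(\R^3)$, changes the surface energy by $O(\eps_k)=o(\lambda_k)$. So the limit is harmonic with zero Neumann data. By the Liouville theorem it is constant, and we may take it to be zero. Writing $c_k:=c_{k,i}$ on $\{\chi_k=i\}$, we thus have $z_k-c_k\to0$ locally in measure.

Fix $R>1$ with $\mu_\infty(\partial B_R)=0$, and let $0<s<\frac12$ and $\rho:=4(R+2)$. Let $D:=B_{R+s}\setminus B_R$, and let $D'$ be the closed $s$-neighborhood of $D$. For large $k$, a point of $B_{R+2}$ that is not $\rho$-good is the center of a ball of some radius $r\leq\rho/\delta_0$ and of $\mu_k$-measure larger than $\delta_0^3r^2$. This forces $r\leq C_R\sqrt{\lambda_k}$. By Vitali's covering lemma, the set of these points has volume $o(1)$. Those lying in $D$ are covered by a union of balls $U_k\subset D'$ with
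\begin{align*}
\HH(\partial^*U_k)\leq C\mu_k(D'),\qquad C\text{ universal}.
\end{align*}

We claim that $\int_{D\setminus U_k}|z_k-c_k|^2\,dx\to0$. If $A_i\cap D\setminus U_k$ has positive measure, then $|A_i\cap B_{R+2}|\geq\frac14|B_1|$ by \eqref{VolumeDensity}. By Young's inequality for convolutions, the potentials $I_k$ of $|\nabla z_k|$ are bounded in $L^4(B_{R+2})$. We may therefore choose a point $x'\in A_i\cap B_{R+2}$ as in Lemma~\ref{LemmaGood} at which $|z_k-c_k|+I_k\leq C_R$. Then \eqref{Riesz} bounds $z_k-c_k$ in $L^4(D\setminus U_k)$, and the claim follows from the convergence in measure.

Take a cutoff $\zeta\in C_c^1(B_{R+s})$ equal to $1$ on $B_R$. We keep $\chi_k$ and replace $z_k$ by $c_k+(1-\zeta)1_{\R^3\setminus U_k}(z_k-c_k)$. Minimality and \eqref{AreaBound} yield
\begin{align*}
\mu_k(B_R)\leq C\mu_k(D')+\frac{C\lambda_k}{s^2}\int_{D\setminus U_k}|z_k-c_k|^2\,dx+C_R\,\eps_k .
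\end{align*}
Hence $\mu_\infty(B_R)\leq C\mu_\infty(D')$. Letting $s\to0$ gives $\mu_\infty(B_R)=0$, a contradiction.
\end{proof}

\subsection{The minimizer at unit scale}

\begin{proof}[Proof of Proposition~\ref{PropositionPoint}~i)]
In this proof, the constants $C$ do not depend on $\Lambda$, while $\eps$ is small depending on $\Lambda$. By \eqref{Calibration} with $\zeta=1$ near $\overline{B_1}$, the excess $e:=\HH(J_\chi\cap B_2)-\HH(Y\cap B_2)$ equals $\frac12\sum_{i<j}\int_{\Sigma_{ij}}|\nu_i-n_{ij}|^2\,d\HH\geq0$. Comparison with $(\bar\chi,\bar v)$ gives
\begin{align}
\label{Comparison}
ae+\mu(B_2)\leq\eps\bigg(\int_{B_2}|\nabla\bar v|^2\,dx+6\pi\bigg)\leq C\Lambda^2\eps .
\end{align}
As $n_{ij}\cdot e_3=0$, it follows that $|D_3\chi|(B_2)\to0$ for $\eps\to0$. Integrating along vertical lines, we obtain $\chi\to\bar\chi$ in $L^1(B_2)$. Since $e\to0$, also $\HH\res J_\chi\rightharpoonup\HH\res Y$.

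By \eqref{Comparison} and Lemma~\ref{LemmaMorrey},
\begin{align}
\label{Morrey}
\mu(B_r(x))\leq C\Lambda^2\eps r^2\qquad\text{for }x\in B_{3/4}\text{ and }r\leq\tfrac14 .
\end{align}
So all points of $B_{3/4}$ are $2r_0$-good, where $r_0:=\delta_0/8$. The estimate \eqref{VolumeDensity} extends by continuity to all $x\in\overline{A_i}\cap B_{3/4}$. From \eqref{Riesz} with $\rho=2|x-x'|$ and \eqref{Morrey}, we get $|v_i(x)-v_i(x')|\leq C\Lambda|x-x'|^{1/2}$ for $|x-x'|\leq r_0$. At $\HH$-a.\,e.\ point outside of $J_\chi$ one phase has density one, so $J_v\subset J_\chi$ in $B_{3/4}$. On $\Sigma_{ij}$, the traces of $v$ are $v_i$ and $v_j$.

Along subsequences $\eps\to0$, the function $v-\bar v$ converges in measure on $Y_i\cap B_2$ to some $z_i\in H^1(Y_i\cap B_2)$ that vanishes outside of $B_1$. As $\int\partial_3z_i\,dx=0$, the estimate \eqref{Comparison} gives $\sum_i\int|\nabla z_i|^2\,dx\leq6\pi$. Hence $\|z_i\|_{L^2}\leq C$.

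Let $r:=\Lambda^{-1/2}\leq r_0$ and $x\in\overline{A_i}\cap B_{1/2}$. For small $\eps$, by \eqref{VolumeDensity} the set $A_i\cap B_r(x)$ contains points with $|v_i-\bar v_i|\leq Cr^{-3/2}$. Consequently
\begin{align}
\label{Uniform}
|v_i(x)-\bar v_i(x)|\leq C\Lambda r^{1/2}+Cr^{-3/2}\leq C\Lambda^{3/4}\leq\Lambda/10,
\end{align}
once $\Lambda$ is a large enough universal constant. We now fix $\Lambda$. By \eqref{Uniform}, $v_3>v_1$ and $v_3>v_2$ on the interfaces in $B_{1/2}$, so that $\partial^*A_3\subset J_v$ there.
\end{proof}

From now on, we denote the set of triple points and the crack opening by
\begin{align*}
S:=\overline{A_1}\cap\overline{A_2}\cap\overline{A_3}\cap B_{2/5},\qquad g:=v_1-v_2\quad\text{on }\overline{A_1}\cap\overline{A_2}\cap B_{1/2}.
\end{align*}
We also introduce the measure $\EE:=|\nabla v|^2\,dx+\HH\res(\Sigma_{12}\cap\{g\neq0\})$. Since the pair minimizes $\tilde F$, the function $v$ minimizes the mass of $\EE$ under compactly supported modifications in $B_{1/2}$ that jump only on $J_\chi$.

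By a \emph{blowup sequence} we mean a sequence of our pairs with $\eps_k\to0$, rescaled around points $y_k\in S$ at radii $r_k\to0$. By \eqref{Morrey}, Lemma~\ref{LemmaPartition} applies to it. By \eqref{VolumeDensity}, the phases converge locally in Hausdorff distance, and the origin lies in the closure of all three limiting phases. After passing to a subsequence and rotating, we may and will assume that the limit is $\bar\chi$.

\subsection{The limit problem}

For a function $w$ on $\overline{Y_1}$ we define
\begin{align*}
\JJ(w,B):=2\int_{Y_1\cap B}|\nabla w|^2\,dx+\HH(\Gamma\cap B\cap\{w\neq0\}).
\end{align*}
This is a version in a wedge of the thin Bernoulli functional of Caffarelli, Roquejoffre, and Sire \cite{CRS}. Let $\MM$ be the class of all $w\in H^1_{loc}(\overline{Y_1})$ with finite $C^{1/2}$ seminorm on $\overline{Y_1}$ such that $\JJ(w,B_R)\leq\JJ(\phi,B_R)$ for all $R$ and all continuous $\phi\in H^1_{loc}(\overline{Y_1})$ equal to $w$ outside of $B_R$.

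\begin{lemma}
\label{LemmaLimit}
Consider a blowup sequence with $|g(y_k)|\leq C\sqrt{r_k}$. Then there is $w\in\MM$ such that, along a subsequence, $g(y_k)/\sqrt{r_k}\to2w(0)$, the rescaled measures $\EE_k$ converge weakly to $\JJ(w,\cdot)$, and the rescaled gradients converge to $\nabla V$ in $L^2_{loc}$. Here $V:=w$ on $Y_1$, $V(x):=-w(x^*)$ on $Y_2$, and $V:=0$ on $Y_3$.

Likewise, if $w_k\in\MM$ have bounded seminorms and converge locally uniformly to $w$, then $w\in\MM$ and $\JJ(w_k,B_R)\to\JJ(w,B_R)$ for all $R$.
\end{lemma}
\begin{proof}
Before rescaling, we subtract $\frac12(v_1+v_2)(y_k)$ on $A_1\cup A_2$ and $v_3(y_k)$ on $A_3$. Denote the resulting functions by $v_k$. Their H\"older extensions from the phases converge locally uniformly to functions $V_i$, and the gradients converge weakly. The limits have Dirichlet energy $O(R^2)$ on $Y_i\cap B_R$.

Adding a test function on $A_1\cup A_2$ or on $A_3$ does not change the surface part of $\EE_k$. Hence $V_3$ is harmonic in $Y_3$ with zero Neumann data. Using test functions that are even in $x_2$, we get the same for $V_1(x)+V_2(x^*)$ in $Y_1$. By the Liouville theorem and our normalization, both functions vanish. We set $w:=V_1$.

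Let $\EE_\infty$ be a weak limit of $\EE_k$. Both parts of $\EE_k$ are lower semicontinuous; for the surface part, this follows from the uniform convergence near points of $\Gamma$ at which $w\neq0$. Thus $\EE_\infty\geq\JJ(w,\cdot)$.

Let $\phi$ be a competitor for $w$ in $B_R$, where $\EE_\infty(\partial B_R)=0$. We extend $\phi$ to a continuous $H^1_{loc}$ function on $\R^3$ and mollify $(|\phi|-\frac1j)_+\operatorname{sign}\phi$. This gives smooth functions $\phi_j\to\phi$ in $H^1(B_{R+1})$ that are supported in $\{\phi\neq0\}$ within $B_{R+1}$. Let $R<R'<R+1$ and let $\zeta\in C_c^1(B_{R'})$ be a cutoff equal to $1$ on $B_R$. We compare $v_k$ with
\begin{align*}
(1-\zeta)v_k+\zeta\,\big(\phi_j(x)1_{A_1}-\phi_j(x^*)1_{A_2}\big).
\end{align*}
For large $k$, the part of $\Sigma_{12}$ on which the second term jumps lies in any given neighborhood of $\overline\Gamma\cap\spt\phi_j$. Letting $k\to\infty$ and then $j\to\infty$, the convergence of the area yields
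\begin{align*}
\EE_\infty(B_R)\leq\JJ(\phi,B_R)+C\,\EE_\infty(\overline{B_{R'}}\setminus B_R).
\end{align*}
The last term vanishes as $R'\to R$. This proves $w\in\MM$. The choice $\phi=w$ shows that both parts of $\EE_k$ converge, so the gradients converge strongly.

The second statement follows from the same comparison, carried out on $Y_1$. The required energy bound is the Caccioppoli inequality
\begin{align}
\label{Caccioppoli}
\JJ(w,B_R)\leq\frac C{R^2}\int_{Y_1\cap B_{2R}}w^2\,dx\qquad\text{for }w\in\MM .
\end{align}
To obtain it, take a cutoff $\zeta$ between $B_R$ and $B_{2R}$. The variations $(1+s\zeta^2)w$ give $\int\nabla w\cdot\nabla(\zeta^2w)\,dx=0$, which bounds $\int\zeta^2|\nabla w|^2\,dx$. The competitor $(1-\zeta^2)w$ then bounds the area term.
\end{proof}

\begin{lemma}
\label{LemmaDecay}
There are $\theta,\delta_1\in(0,1)$ such that every $w\in\MM$ with $\JJ(w,B_1)\leq\delta_1$ satisfies $\JJ(w,B_\theta)\leq\frac12\delta_1\theta^2$.
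\end{lemma}
\begin{proof}
Consider $w_k\in\MM$ with $\JJ(w_k,B_1)\leq\delta_k\to0$. As $w_k$ vanishes on most of $\Gamma\cap B_1$, the functions $w_k/\sqrt{\delta_k}$ are bounded in $H^1(Y_1\cap B_1)$ by a universal constant. Any weak limit $z$ is harmonic, vanishes on $\Gamma$, and has zero Neumann data on $\Gamma'$. The least degree of a homogeneous solution to this mixed problem is $\frac34$, so $\int_{Y_1\cap B_{2\theta}}z^2\,dx\leq C\theta^{9/2}$. By \eqref{Caccioppoli}, $\limsup\delta_k^{-1}\JJ(w_k,B_\theta)\leq C\theta^{5/2}$. It suffices to choose $\theta$ with $C\theta^{1/2}\leq\frac14$, and then $\delta_1$ small.
\end{proof}

\subsection{Classification of the limits}

\begin{lemma}
\label{LemmaClassification}
Let $w\in\MM$ satisfy $w(0)=0$ and $\JJ(w,B_R)\geq\delta_1R^2$ for all $R>0$. Then $w(x)=\pm W(x_1,x_2,\pm x_3)$, where $W$ does not depend on $w$. The function $W$ is nonnegative, nondecreasing in $x_3$, and homogeneous of degree $\frac12$, and it satisfies \eqref{Beta}.
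\end{lemma}
\begin{proof}
By \eqref{Caccioppoli}, we have $\JJ(w,B_R)\leq CR^2$ for all $R$.

\emph{Step 1: $w$ is monotone in $x_3$.} We use the method of Savin and Valdinoci \cite{SavinValdinoci}. Let $\zeta_R$ be the logarithmic cutoff that equals $1$ on $B_{\sqrt R}$ and vanishes outside of $B_R$. Fix $s\in\R$, and for large $R$ define $w^\pm$ by $w^\pm(x\pm s\zeta_R(x)e_3)=w(x)$. These deformations preserve $Y_1$ and $\Gamma$. The first-order terms in the energies cancel, so that
\begin{align*}
\JJ(w^+,B_R)+\JJ(w^-,B_R)-2\JJ(w,B_R)\leq Cs^2\int_{Y_1}|\nabla\zeta_R|^2|\nabla w|^2\,dx\leq\frac{Cs^2}{\log R}.
\end{align*}
The energies of $\max\{w,w^+\}$ and $\min\{w,w^+\}$ add up to those of $w$ and $w^+$. Comparing $w$ with $w^-$ and with $\min\{w,w^+\}$, we infer
\begin{align*}
\JJ(\max\{w,w^+\},B_R)\leq\JJ(w,B_R)+Cs^2/\log R .
\end{align*}
On any fixed ball, $w^+=w(\cdot-se_3)$ for large $R$. Hence $\max\{w,w(\cdot-se_3)\}$ is harmonic in $Y_1$, since otherwise a harmonic replacement would contradict the minimality of $w$. By the strong maximum principle, $w(\cdot-se_3)-w$ does not change sign. Letting $s\to0$, we see that $\partial_3w$ does not change sign.

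\emph{Step 2: The homogeneous case.} Suppose that $w=|x|^{1/2}f(x/|x|)$. Let $Z$ be the zero set of $f$ on the arc $\Gamma\cap\mathbb S^2$. Let $H_Z$ be the closure in $H^1(Y_1\cap\mathbb S^2)$ of the $H^1$ functions that are continuous up to the boundary and vanish on $Z$. Variations that vanish on the cone over $Z$ do not increase the area term. So $f$ is an eigenfunction of the Laplace-Beltrami operator in $H_Z$, with eigenvalue $\frac34$.

If $f$ changed sign, its positive and negative parts would show that the first positive Neumann eigenvalue of $Y_1\cap\mathbb S^2$ is at most $\frac34$. But this eigenvalue equals $2$. Changing the signs of $w$ and of $x_3$ if necessary, we may thus assume that $w\geq0$ and $\partial_3w\geq0$. Then $\frac34$ is the first eigenvalue in $H_Z$, which is simple, and $Z$ is a subarc starting at the pole $-e_3$. It is neither empty nor the whole arc, as the first eigenvalue would then be $0$ or $\frac{21}{16}$. Thus
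\begin{align}
\label{Front}
\Gamma\cap\{w\neq0\}=\Gamma\cap\{x_3>\kappa x_1\}\qquad\text{for some }\kappa\in\R .
\end{align}

Let $\tilde w$ be another homogeneous solution, normalized in the same way. The arcs $Z$ and $\tilde Z$ are nested, say $Z\subset\tilde Z$. Then $\tilde f$ belongs to $H_Z$ and has Rayleigh quotient $\frac34$, so $\tilde w=cw$ for some $c>0$. Now consider the first variation of $\JJ$ along the vector field $\zeta e_3$, with $\zeta\in C_c^1(\R^3)$. It vanishes for both $w$ and $cw$. By \eqref{Front}, the area term contributes $-\int_0^\infty\zeta(s,0,\kappa s)\,ds$ in both cases, which is nonzero for suitable $\zeta$. The Dirichlet term is quadratic in $w$. Therefore $c=1$, and we may call this unique solution $W$.

Since $W\geq0$ is nondecreasing in $x_3$, we have $\beta\geq0$, with equality only if $W$ is constant on the vertical lines in $\Gamma'$. In that case $\partial_3W$ would have vanishing Cauchy data on $\Gamma'$, and so it would vanish identically. This contradicts \eqref{Front}, and \eqref{Beta} follows.

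\emph{Step 3: The general case.} Since the wedge is rigid, the argument of Weiss \cite{Weiss} applies to $\JJ$. Set
\begin{align*}
\Phi(r):=r^{-2}\JJ(w,B_r)-r^{-3}\int_{Y_1\cap\partial B_r}w^2\,d\HH .
\end{align*}
Comparing $w$ with the $\frac12$-homogeneous extension of its values on $\partial B_r$, we get for a.\,e.\ $r$
\begin{align*}
\frac d{dr}\JJ(w,B_r)-\frac2r\JJ(w,B_r)\geq2\int_{Y_1\cap\partial B_r}|\partial_rw|^2-\frac{w^2}{4r^2}\,d\HH .
\end{align*}
It follows that $\Phi'(r)\geq2r^{-2}\int_{Y_1\cap\partial B_r}(\partial_rw-\frac w{2r})^2\,d\HH$. By Lemma~\ref{LemmaLimit}, subsequential limits of $r^{-1/2}w(r\,\cdot)$ for $r\to0$ and for $r\to\infty$ again satisfy the assumptions of the lemma. They have constant $\Phi$, so they are homogeneous. By Step~2, both coincide with $W$ up to the two signs. Hence $\Phi(0+)=\Phi(\infty)$, and $w$ itself is homogeneous.
\end{proof}

\subsection{The end of the crack front}

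\begin{proof}[Proof of Proposition~\ref{PropositionPoint}~ii)]
\emph{Step 1: Choice of $x_0$.} Whenever the sets $\overline{A_i}$ converge locally to $\overline{Y_i}$ in Hausdorff distance, each point of the spine is a limit of triple points. Indeed, take a small horizontal equilateral triangle centered at this point, with vertices in the directions $b_i$. Eventually, the $i$-th vertex lies in $\overline{A_i}$, and the side joining the $i$-th and the $j$-th vertex lies in $\overline{A_i}\cup\overline{A_j}$. By the Knaster--Kuratowski--Mazurkiewicz lemma, the triangle contains a point of $\overline{A_1}\cap\overline{A_2}\cap\overline{A_3}$.

Applying this to blowup sequences, we find a universal $r_1\in(0,\frac1{100})$ such that the following holds for small $\eps$. For any $y,y'\in S\cap B_{3/8}$ with $|y-y'|\leq r_1$, there is a point of $S$ within distance $\frac1{10}|y-y'|$ of their midpoint.

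Applying it at unit scale, we find for small $\eps$ a chain of points in $S\cap B_{1/3}$ that leads from $\{x_3>\frac15\}$ to $\{x_3<-\frac15\}$ in steps shorter than $r_1$. By \eqref{Uniform}, $g$ is positive at its first point and negative at its last one. So there are $y,y'\in S\cap B_{1/3}$ with $|y-y'|\leq r_1$ and $g(y)>0\geq g(y')$. We replace one of them by an approximate midpoint, preserving the inequalities, and iterate. Each step reduces the distance by a factor of at most $\frac35$. In the limit we obtain a point $x_0\in S$ with $g(x_0)=0$ that is a limit of points $y\in S$ with $g(y)>0$.

\emph{Step 2: A density lower bound.} We claim that there is a universal $r_2>0$ such that for small $\eps$
\begin{align}
\label{Nondegeneracy}
\EE(B_r(y))>\delta_1r^2\qquad\text{for all }y\in S\text{ with }g(y)\neq0\text{ and all }r\leq r_2 .
\end{align}
First observe that $\HH(\Sigma_{12}\cap B_r(y))\geq r^2$ for all $y\in S$ if $\eps$ and $r$ are small, because along blowup sequences this area ratio tends to $\HH(\Gamma\cap B_1)=\frac\pi2$. So \eqref{Nondegeneracy} holds as long as $g$ has no zero in $B_r(y)$.

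If the claim were false, there would be a blowup sequence in which $r_k>0$ is the smallest radius with $\EE(B_{r_k}(y_k))\leq\delta_1r_k^2$. Then $g$ has a zero in $B_{r_k}(y_k)$, and thus $|g(y_k)|\leq C\sqrt{r_k}$. Lemma~\ref{LemmaLimit} provides $w\in\MM$ with $\JJ(w,B_1)\leq\delta_1$ and $\JJ(w,B_\theta)\geq\delta_1\theta^2$. This contradicts Lemma~\ref{LemmaDecay}.

\emph{Step 3: Conclusion.} Letting $y\to x_0$ in \eqref{Nondegeneracy}, we get $\EE(B_r(x_0))\geq\delta_1r^2$ for all $r\leq r_2$. As $g(x_0)=0$, Lemma~\ref{LemmaLimit} applies to every blowup sequence centered at the points $x_0$. Its limit satisfies $w(0)=0$ and $\JJ(w,B_R)\geq\delta_1R^2$ for all $R$. In particular, functions as in Lemma~\ref{LemmaClassification} exist, and that lemma identifies the limit as $\pm W(x_1,x_2,\pm x_3)$.
\end{proof}

\end{document}
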